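\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\En}{\mathcal E}
\newcommand{\tg}{\widetilde g}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}

\begin{document}

\title{Einstein Metrics on All Dehn Fillings in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in all sufficiently high dimensions, every Dehn filling of every finite volume hyperbolic manifold carries an Einstein metric of negative scalar curvature, however short the filling curves are. In any dimension $n\geq4$, the number of slopes that must be excluded on each cusp is bounded by an absolute constant.
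\end{abstract}

\maketitle

\section{Introduction.}

Anderson \cite{An} extended Thurston's Dehn filling theorem to dimensions $n\geq4$: sufficiently long fillings of a cusped hyperbolic $n$-manifold carry metrics with
\begin{equation}\label{ein}
Ric_g=-(n-1)g.
\end{equation}
The purpose of this paper is to show that when $n$ is large, no condition on the filling is needed.

Let $(N,g_{-1})=\Hy^n/\Gamma$ be a complete hyperbolic manifold of finite volume. The group $\pi_1(E)$ of an end $E$ acts on a horosphere $\R^{n-1}$ and contains a lattice of translations. We always measure lengths on the horosphere where \emph{the shortest of these translations has length $1$}. The cusps so defined are embedded and disjoint, cf.\ \S2.1.

A \emph{slope} on $E$ is a translation $\sigma\neq0$ in $\pi_1(E)$ which generates a normal subgroup with torsion-free quotient. On a toral end this is just a primitive lattice vector, or a simple closed geodesic; on other ends, compare the admissible fillings of \cite{An}. Dehn filling along $\sigma$ replaces $E$ by $(D^2\times\R^{n-2})/(\pi_1(E)/\langle\sigma\rangle)$, so that $\sigma$ bounds a disc. Let $M=M_{\bar\sigma}$ be the result of filling any non-empty collection of ends along slopes $\bar\sigma=(\sigma_1,\dots,\sigma_p)$, and put
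$$\ell=\min_j|\sigma_j|\geq1.$$

\begin{theorem}\label{main}
There is an absolute constant $A$ with the following property. Let $N$ be any complete hyperbolic $n$-manifold of finite volume, $n\geq4$. If
$$\ell\geq A/n,$$
then $M_{\bar\sigma}$ admits a complete Einstein metric $g$ satisfying \eqref{ein}, of finite volume and bounded curvature. In particular, if $n\geq A$, then every Dehn filling of $N$ admits such a metric.
\end{theorem}

The metric $g$ is close to the explicit metric $\tg$ of \eqref{approx} below:
\begin{equation}\label{close}
\|g-\tg\|_{C^2(\tg)}\leq\Big(\frac{A}{2n\ell}\Big)^{n-1}.
\end{equation}

In \cite{An} the required length depends on $N$. Bamler \cite{B1} gave a complete proof for several cusps, with a threshold depending on $n$ and an upper bound for the volume, and asked whether the dependence on the volume can be removed. His is the form of the theorem recorded in the recent survey \cite{Le}. (His lengths differ from ours by a factor controlled by $n$.) In dimension $3$, Hodgson and Kerckhoff \cite{HK} obtained universal bounds in terms of normalized length, and Hamenst\"adt and J\"ackel \cite{HJ} filled arbitrarily many sparsely distributed cusps by an analytic method. For $n\geq4$, J\"ackel \cite{J} proved a perturbation theorem with no volume bound, assuming negative curvature and an error which is small in $L^2$.

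Theorem \ref{main} answers Bamler's question. Its main point, however, is that the threshold tends to zero with the dimension, and so falls below the length of every slope. This has no analogue for $n=3$, where hyperbolic knot complements have $S^3$ as a filling. The number of slopes left out is bounded over all dimensions at once.

\begin{corollary}\label{count}
For any $n\geq4$ and any $N$, one may exclude at most $e^{2A}$ slopes on each end so that all remaining Dehn fillings admit metrics as in Theorem \ref{main}.
\end{corollary}

Long fillings are aspherical, by the $2\pi$ theorem of Gromov and Thurston, cf.\ \cite[\S2.1]{An}. Short fillings give Einstein manifolds of a different kind.

\begin{corollary}\label{nonasph}
For every $n\geq\max(A,4)$, some hyperbolic $n$-manifold with toral ends has a closed Dehn filling which satisfies \eqref{ein} and is not aspherical.
\end{corollary}

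We have not computed $A$, and the theorem does not decide the fillings with $\ell<A/n$ in the finitely many dimensions $4\leq n<A$.

\medskip

The approximate solution is Anderson's, obtained by inserting a toral black hole in each filled end. The meridian of the black hole has period $4\pi/(n-1)$, so even for $\ell=1$ the error is at most $(C/n)^{n-1}$. It therefore suffices to carry out the perturbation with constants which are independent of $N$ and grow at most exponentially in $n$.

Near the cores this is done with an explicit scalar barrier. Elsewhere the difficulty comes from the trivial Einstein variations of \cite{B1}, which change the flat metric on a family of horospheres and do not decay. We fix a point $o\in\Hy^n$ and estimate a square function measuring how far a solution is from being a trivial variation, as seen from $o$. Near a cusp, a $\Gamma$-invariant form cannot look trivial both from $o$ and from its image under the unit translation, unless it is small. This allows us to damp the Green kernel each time a ray from $o$ enters a cusp, which makes the total contribution of the cusps summable.

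The treatment of the quadratic terms by a square function and a divergence structure follows an idea of Koch and Lamm \cite{KL}, used for cusps by Bamler \cite{B2}. The use of short loops is in the spirit of McMullen's inflexibility theorem \cite{Mc}.

Background material is collected in \S2, and Theorem \ref{main} is proved in \S3. The corollaries are proved in \S4. Appendix A contains the computations on $\Hy^n$.

\section{Background Material.}

Throughout, $m=n-1\geq3$. \emph{The letter $K$ denotes positive constants bounded by $C^n$, with $C$ absolute}; its value may change from line to line. All tensors that occur have rank bounded independently of $n$, so contractions cost only powers of $n$, which are absorbed in $K$. We write $\|h\|_{C^2}=\sup(|h|+|\nabla h|+|\nabla^2h|)$.

\medskip

{\bf \S 2.1.} The normalized cusps of $N$ lift to open horoballs $B\subset\Hy^n$. For each $B$ there are upper half-space coordinates $(x,y)$ with $B=\{y>1\}$; we write $y_B$ for this height function.

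These horoballs are pairwise disjoint. To see this, place two of the centers at $\infty$ and $0$. The shortest translations are $x\mapsto x+v$ and the conjugate of some $x\mapsto x+v'$ by inversion in the unit sphere. The horoballs are then $\{y>|v|\}$ and a ball of diameter $1/|v'|$. Both isometries preserve the copy of $\Hy^3$ over a plane containing $v,v'$, and they generate a discrete subgroup of $PSL(2,\mathbb C)$. The Shimizu--Leutbecher lemma \cite[II.C]{Ma} says that then $|v||v'|\geq1$.

\medskip

{\bf \S 2.2.} Given a background metric $\tg$, with connection $\nabla$, we use the DeTurck form of \eqref{ein}:
$$\Phi(g)=2(Ric_g+mg)-\mathcal L_Xg,\qquad X^l=g^{pq}(\Gamma^l_{pq}-\widetilde\Gamma^l_{pq}).$$

\begin{lemma}\label{gauge}
Suppose $g$ is complete and of bounded curvature, $Ric_g\leq-g$, and $X$ is bounded. If $\Phi(g)=0$, then $g$ satisfies \eqref{ein}.
\end{lemma}

\begin{proof}
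As in \cite[Lemma 2.1]{An}, the Bianchi identity gives $\Delta_gX+Ric_g(X)=0$. Thus $\Delta_g|X|^2\geq2|X|^2$, and $X=0$ by the Omori--Yau maximum principle.
\end{proof}

The unknown will be the symmetric tensor $h$ defined by $g^{-1}=\tg^{-1}-h$. Let $\Psi(h)$ be $\Phi(g)$ with both indices raised by $g$. By \cite[Lemma 2.1]{Sh},
\begin{equation}\label{psi}
\Psi(h)=-g^{pq}\nabla_p\nabla_qh+P(h,\nabla h).
\end{equation}
Here $P$ is the sum of $2mg^{-1}$ and a fixed number of contractions of $g^{\pm1}$, $\tg^{\pm1}$ with either $Rm_{\tg}$ or $\nabla h\otimes\nabla h$. So, for $|h|+|\nabla h|\leq\frac12$ and $|Rm_{\tg}|\leq K$, the partial derivatives of $P$ of order at most three are bounded by $K$. Where $\tg$ satisfies \eqref{ein},
$$\Psi(h)=Lh-Q(h),\qquad Lh=\nabla^*\nabla h-2\mathring Rh,\qquad |Q(h)|\leq K\|h\|_{C^2}^2,$$
with $\mathring R$ the action of the curvature on symmetric forms. For the hyperbolic background we write $\Psi_{-1}$. In this case $\mathring Rh=h-(\tr h)g_{-1}$, and with $\Dv h=\nabla^ph_{p\,\cdot}$ one has the standard identities
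\begin{equation}\label{comm}
\tr Lh=(\nabla^*\nabla+2m)\tr h,\qquad \Dv Lh=(\nabla^*\nabla+m)\Dv h.
\end{equation}

Let $a$ be a small constant trace-free matrix, and let $h=y^2a^{ij}\partial_{x_i}\partial_{x_j}$ on the upper half-space. Then $g$ is again hyperbolic, and $X=(\tr a)\,y\partial_y=0$. Hence these \emph{trivial variations} form a linear space of exact solutions, and satisfy
\begin{equation}\label{triv}
Lh=0,\qquad Q(h)=0.
\end{equation}

\medskip

{\bf \S 2.3.} The toral black hole metric on $D^2\times\R^{n-2}$ is
$$g_{BH}=V^{-1}dr^2+Vd\phi^2+r^2g_{\R^{n-2}},\qquad V=r^2(1-r^{-m}),$$
with $r\geq1$ and $\phi$ of period $4\pi/m$. It is smooth and satisfies \eqref{ein}. By \cite[\S2.2]{An}, its curvature operator is diagonal in the coordinate frame, with sectional curvatures, for $i,j\geq3$,
$$\sec_{12}=-1+\frac{(n-2)(n-3)}{2r^m},\qquad \sec_{1i}=\sec_{2i}=-1-\frac{n-3}{2r^m},\qquad \sec_{ij}=-1+\frac1{r^m}.$$
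Thus $Rm$ is a polynomial in $r^{-m}$, the metric, and the projection $\Pi$ onto the factor $\R^{n-2}$. Also $\nabla\Pi$ is algebraic in $\Pi$ and $d\log r$, while $|d\log r|\leq1$ and $\nabla^2r=\frac12V'(1-\Pi)+r^{-1}V\Pi$. It follows that
\begin{equation}\label{curv}
|\nabla^jRm|\leq K,\qquad j\leq2.
\end{equation}

\begin{lemma}\label{core}
Let $\rho\geq4$, and let $\Omega$ be a compact quotient of $\{r\leq\rho\}$. Every smooth symmetric form $h$ on $\Omega$ satisfies
$$\sup_\Omega|h|\leq K\rho^{4m/5}\big(\sup_{\partial\Omega}|h|+\sup_\Omega|Lh|\big).$$
\end{lemma}

\begin{proof}
The eigenvalues of $\mathring R$ are $-m$, $-\sec_{12}$, $-\sec_{1i}$, $-\sec_{ij}$ and $\sec_{12}-2\sec_{1i}$, and the last is the largest. By Kato's inequality, wherever $h\neq0$,
\begin{equation}\label{kato}
(-\Delta-\Upsilon)|h|\leq|Lh|,\qquad \Upsilon=2+(m+1)(m-2)r^{-m}.
\end{equation}
From $\Delta u=r^{1-m}(r^{m-1}Vu_r)_r$ for $u=u(r)$, one finds
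$$(-\Delta-\Upsilon)r^{-p}=r^{-p}\big[(p(m-p)-2)(1-r^{-m})+m(p-m+1)r^{-m}\big].$$
For $m\leq5$ put $\varphi_0=r^{1-m}$. For $m\geq6$ put $\varphi_0=r^{1/2-m}+r^{-1/2}/(2m^2)$; here the bracket is at least $\frac34$ for $p=m-\frac12$, and at least $-m^2r^{-m}$ for $p=\frac12$. In both cases $(-\Delta-\Upsilon)\varphi_0\geq0$. Hence $\varphi=2\varphi_0/\varphi_0(\rho)-1$ satisfies
\begin{equation}\label{barrier}
1\leq\varphi\leq K\rho^{4m/5},\qquad(-\Delta-\Upsilon)\varphi\geq1\quad\text{on }\Omega.
\end{equation}
At a positive interior maximum of $|h|/\varphi$, \eqref{kato} and \eqref{barrier} give $|h|/\varphi\leq|Lh|$. The lemma follows.
\end{proof}

{\bf \S 2.4.} Fix $o\in\Hy^n$, with polar coordinates $(t,\theta)$, and set $\nu=\nabla t$, $\lambda=\coth t$. Let $d\theta$ be the round probability measure, and normalize the volume as $dv=\sinh^mt\,dt\,d\theta$. The Green function of $-\Delta$ is then $G=\int_t^\infty\sinh^{-m}$. Since $\lambda$ is decreasing,
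\begin{equation}\label{G1}
|G'|=\sinh^{-m}t\leq m\lambda G.
\end{equation}
On functions of a height $y$, one has $\Delta=(y\partial_y)^2-my\partial_y$. Hence, for $u\geq0$,
\begin{equation}\label{G2}
\int G\,u(y)\,dv=\frac1m\int_0^\infty\min\{1,(y(o)/y)^m\}\,u(y)\,\frac{dy}y.
\end{equation}

Define skew endomorphisms $J_YZ=\langle\nu,Z\rangle Y-\langle Y,Z\rangle\nu$, acting on tensors as derivations, and let
$$D=\nabla-\lambda J.$$
This is a metric connection with $D\nu=0$ and $DJ=0$. It equals $\nabla$ in the radial direction, and the intrinsic connection along the spheres. For $t\geq1$ its torsion is $O(K)$ and its curvature is $O(Ke^{-2t})$, and the same holds for their derivatives. We write $u'=D_\nu u$, and $\partial$, $\dv$ for the derivative and divergence along the spheres. Indices $i,j,l$ are tangential from now on, and $\Delta_D=\tr D^2+m\lambda D_\nu$.

Decompose a symmetric form as $h=h_0+h_1+h_2$. Here $h_0$ is tangential and trace-free, $h_1$ is the mixed part, and $h_2$ lies in the span of $g_{-1}$ and $\nu\otimes\nu$. This splitting is $D$-parallel. Under the map $-1$ of $\nu^\perp$, the part $h^+=h_0+h_2$ is even and $h_1$ is odd. We also write $h=(a,b,c)$ for $h=a+b\otimes\nu+\nu\otimes b+c\,\nu\otimes\nu$, with $a,b$ tangential, and $I$ for the tangential metric. The next two lemmas are proved in Appendix A.

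\begin{lemma}\label{formulas}
For $t\geq1$,
\begin{equation}\label{L1}
Lh=-\Delta_Dh-2\lambda\textstyle\sum_iJ_i\partial_ih+nh_1+2mh_2+O(Ke^{-2t}|h|).
\end{equation}
If $\tr h=0$, then $\sum_i|J_ih|^2\geq2|h|^2$, and up to errors $O(Ke^{-2t})(|h|+|Dh|)$,
\begin{align}
-Lh&=\big(\Delta_Da+2(\partial b+\partial b^T)+2cI,\ \ \Delta_Db+2\partial c-2\dv a-nb,\ \ \Delta_Dc-4\dv b-2mc\big),\label{L2}\\
\Dv h&=(\dv a+b'+nb)+(\dv b+c'+nc)\nu.\label{L3}
\end{align}
\end{lemma}

For fixed $n$, the decay of the Green kernel of $L$ is well known, cf.\ \cite{Lee}. We need its leading term, and the dependence on $n$. Let $\xi$ be a trace-free form at $o$ with $|\xi|=1$, extended by radial parallel transport. Its parts $\xi_j$ come from fixed sections over the unit sphere, so for $t\geq1$,
\begin{equation}\label{xi}
\xi_j'=0,\qquad|\partial\xi_j|\leq Ke^{-t},\qquad|\partial^2\xi_j|\leq Ke^{-2t}.
\end{equation}

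\begin{lemma}\label{green}
There is a trace-free form $k$, smooth away from $o$, such that $Lk$ is the point mass $\xi$ at $o$ and $|k|\leq KG$. For some constant $\gamma$ with $|\gamma|\leq K$, and all $t\geq1$,
$$|k-\gamma\sinh^{-m}t\;\xi_0|+|\partial k|\leq Ke^{-(m+1/2)t},\qquad|k'|\leq Ke^{-mt}.$$
\end{lemma}

\section{Proof of Theorem \ref{main}.}

The proof is divided into three steps.

\medskip

{\bf Step I. The Approximate Solution.}

\medskip

For an end filled along $\sigma$, put
$$R=\frac{m|\sigma|}{4\pi},\qquad r=\frac Ry.$$
The smallest of these numbers is $R_{min}=m\ell/4\pi$. The hypothesis of Theorem \ref{main} says that $R_{min}$ exceeds a large absolute constant.

Fix a smooth function $\zeta$ with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. With $x_1$ in the direction of $\sigma$, define for $1\leq y\leq R$
\begin{equation}\label{approx}
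\tg=y^{-2}\big(\omega^{-1}dy^2+\omega\,dx_1^2+dx_2^2+\dots+dx_m^2\big),\qquad\omega=1-\zeta(y)(y/R)^m.
\end{equation}
Modulo $\sigma$, the coordinate $\phi=x_1/R$ has period $4\pi/m$, so this is $g_{BH}$ for $y\geq2$. The group $\pi_1(E)/\langle\sigma\rangle$ acts isometrically and properly discontinuously, and it acts freely since it is torsion-free. Setting $\tg=g_{-1}$ elsewhere gives a smooth metric on $M$. One has
\begin{equation}\label{diff}
|\nabla^j(\tg-g_{-1})|\leq K(y/R)^m\qquad\text{for }1\leq y\leq R/2,\ j\leq4.
\end{equation}
Consequently $\tg$ satisfies \eqref{curv} everywhere, the error $\Psi(0)$ is supported in the regions $1\leq y\leq2$, and
\begin{equation}\label{err}
\|\Psi(0)\|_{C^2}\leq KR_{min}^{-m}.
\end{equation}

\medskip

{\bf Step II. Analysis on the Hyperbolic Manifold.}

\medskip

Let $R_*\geq1$, and suppose a number $R\geq R_*$ is attached to each end of $N$. Put $s=9m/10$, and define
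$$w=(y/R)^s+R_*^{-s}\,\mathbf 1_{\{y\leq2\}}$$
on each cusp $\{y>1\}$, and $w=0$ outside the cusps. This step is devoted to the following estimate.

\begin{proposition}\label{outer}
Let $h$ be a smooth symmetric form of compact support on $N$, with $\|h\|_{C^2}\leq\delta\leq1/K$. Suppose that either $Lh=Q(h)+f$ or $Lh=f$, where $|f|\leq\delta w$. Then
$$|h|\leq K\delta\,(\delta+w+R_*^{-s/3})\quad\text{on }N.$$
\end{proposition}

Lift everything to $\Hy^n$, and let $o$ be the point at which $h$ is to be estimated. Put $\kappa=R_*^{-2s/3}$. We may assume $\delta>0$, $\kappa\leq1/5$ and $w(o)\leq1$, since otherwise there is nothing to prove.

For each horoball $B$ not containing $o$, let $p_B$ be the point of height $y_B=e^2$ vertically above $o$. The unit ball about $p_B$ lies in $B\cap\{t\geq1\}$. Define
$$\chi=\sum_{B\not\ni o}\big(1-\operatorname{dist}(p_B,\cdot)\big)_+^2,\qquad\psi(t,\theta)=\exp\Big(-\kappa\int_0^t\chi(u,\theta)\,du\Big).$$
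By \S2.1, $0\leq\chi\leq1$ and $|\nabla\chi|^2\leq4\chi$. Let $\mu$ be the measure $\psi\,dt\,d\theta$ on $\{t\geq1\}$, and let $\|\cdot\|$ be the norm of $L^2(\mu)$. By \eqref{G1}, $d\mu\leq K\psi G\,dv$. Finally set
$$U=(h_1,h_2,Dh),\qquad\En=\|U\|^2+\|DU\|^2,\qquad S=\int\psi wG\,dv.$$
The square function $\En$ does not involve $h_0$ undifferentiated.

\begin{lemma}\label{weight}
The following hold.
\begin{enumerate}
\item[(i)] $|\nabla\log\psi|\leq3\kappa$, $\ \|\nabla\log\psi\|^2\leq5\kappa$, and $\int\chi\,d\mu\leq1/\kappa$.
\item[(ii)] The measure $\mu$ is finite, and $S\leq K(w(o)+\sqrt\kappa)$.
\item[(iii)] $\int\chi|h|^2d\mu\leq K\En$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Since $\psi'=-\kappa\chi\psi$, one has $\kappa\int\chi\psi\,dt\leq1$ on each ray. Since $\sinh u/\sinh t\leq e^{u-t}$ for $u\leq t$,
$$|\partial\log\psi|^2\leq\Big(2\kappa\int_0^te^{u-t}\sqrt\chi\,du\Big)^2\leq4\kappa^2\int_0^te^{u-t}\chi\,du.$$
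This gives the pointwise bound. For the $L^2$ bound, multiply by $\psi(t)\leq\psi(u)$ and integrate in $t$.

(ii). For $B\not\ni o$, the point $p_B$ is at distance $2-\log y_B(o)$ from $o$. The ball of radius $\frac12$ about it has $dv$-volume at least $2^{-n}/n$. Hence $\int_B\chi\,d\mu\geq K^{-1}y_B(o)^m\psi(p_B)$, and by (i),
\begin{equation}\label{sum}
\sum_{B\not\ni o}y_B(o)^m\psi(p_B)\leq K/\kappa.
\end{equation}
Suppose $y_B(o)\leq c\leq1$. A geodesic from $o$ which enters $\{y_B>c\}$ does so within distance $1$ of the vertical line through $o$, hence within distance $3+|\log c|$ of $p_B$. As $\psi$ decreases along rays and $\log\psi$ is $1$-Lipschitz,
\begin{equation}\label{shadow}
\psi\leq e^3c^{-1}\psi(p_B)\quad\text{on }\{y_B>c\}.
\end{equation}
By \eqref{G2}, $\int_BwG\,dv$ is at most $KR_*^{-s}y_B(o)^m$ if $o\notin B$, and at most $K(w(o)+R_*^{-s})$ if $o\in B$. Now \eqref{sum} and \eqref{shadow}, with $c=1$, give the bound on $S$, because $R_*^{-s}/\kappa=\sqrt\kappa$.

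Next choose $c=c(N)$ so that the sets $\{y_B>c\}$ cover $\Hy^n$. By \eqref{G2}, $G$ is integrable on each of them, with integral at most $(y_B(o)/c)^m$ except for the finitely many which contain $o$. So \eqref{sum} and \eqref{shadow} show that $\mu$ is finite. No bound on its mass will be used.

(iii). Let $z$ lie in the unit ball about $p_B$, and let $\tau\in\Gamma$ be a unit translation of $B$. Denote by $\bar\nu,\bar\lambda,\bar D$ the objects of \S2.4 centered at $\tau^{-1}o$. The geodesic through $o$ and $\tau^{-1}o$ stays below height $\sqrt5/2$, while $y_B(z)\geq e$. Hence $\nu\neq\bar\nu$ at $z$, and this remains true in the limiting case $y_B(o)=0$. The whole configuration lies in a copy of $\Hy^3$, so by compactness $|\nu-\bar\nu|$ has an absolute positive lower bound. The same is then true of $v=\lambda\nu-\bar\lambda\bar\nu$, since $\lambda,\bar\lambda\geq1$.

Now $\bar D-D$ is given by the formula for $J$, with $v$ in place of $\nu$. By Lemma \ref{formulas}, $|\bar Dh-Dh|$ controls the trace-free part of $h(z)$. The trace is controlled by $h_2$. Since $h$ is $\tau$-invariant, $|\bar Dh|(z)=|Dh|(\tau z)$. Thus
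$$|h|(z)\leq K\big(|U|(z)+|U|(\tau z)\big).$$
The points $z$ and $\tau z$ lie in $B\cap\{t\geq1\}$ and are less than $1$ apart, so the density $d\mu/dv$ differs between them by a factor at most $K$. Squaring, integrating and summing over the disjoint horoballs gives (iii).
\end{proof}

Let $u$ be a function and $Y$ a vector field, both bounded with bounded derivatives. Since $\psi$ and $\lambda\psi$ decrease along rays, and $\|\nabla\log\psi\|\leq1$, integration by parts gives
\begin{equation}\label{ibp}
\Big|\int u'd\mu\Big|+\Big|\int\lambda u'd\mu\Big|\leq K\sup|u|,\qquad\Big|\int\tr DY\,d\mu\Big|\leq\sup|Y|+\|Y\|.
\end{equation}
There are no terms at infinity, because $\mu$ is finite. In particular, for a tensor $u$ with $|u|+|Du|\leq K\delta$,
\begin{equation}\label{ibp2}
\int\langle\Delta_Du,u\rangle\,d\mu=-\|Du\|^2+O(K)(\delta^2+\delta\|Du\|).
\end{equation}
The same holds with $\nabla$ and $-\nabla^*\nabla$ in place of $D$ and $\Delta_D$.

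The next estimate is linear. It is a version, along the spheres, of the Weitzenb\"ock argument for infinitesimal rigidity, cf.\ \cite[12.H]{Be}.

\begin{lemma}\label{energy}
With $F=Lh$, one has $\ \En\leq K\big(\delta^2+\|F\|^2+\big|\int\langle F,h_0\rangle d\mu\big|\big)$.
\end{lemma}

\begin{proof}
Put $\Theta=\delta+\|F\|$, and write $\simeq$ for equality up to $O(K)\Theta(\Theta+\sqrt\En)$. We first estimate $\|U\|$. Pairing the first identity in \eqref{comm} with $\tr h$ and using \eqref{ibp2} gives $\|\tr h\|+\|\nabla\tr h\|\leq K\Theta$. Since $L$ preserves trace-free forms, we may therefore assume $\tr h=0$, so that $\tr a=-c$.

Pair the second identity in \eqref{comm} with $\beta=\Dv h$, and move the derivative off $F$ by \eqref{ibp}. This gives
$$\|\nabla\beta\|^2+m\|\beta\|^2\leq K\Theta(\Theta+\|\beta\|+\|\nabla\beta\|),$$
so $\|\beta\|\leq K\Theta$. Hence, by \eqref{L3} and \eqref{ibp},
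\begin{gather}
\int\langle\partial b,a\rangle d\mu\simeq-\int\langle b,\dv a\rangle d\mu\simeq n\|b\|^2,\qquad
\int\langle\partial c,b\rangle d\mu\simeq-\int c\dv b\,d\mu\simeq n\|c\|^2,\notag\\
\|\dv a\|^2\simeq\|b'\|^2+n^2\|b\|^2.\label{e0}
\end{gather}
Pairing the three components of \eqref{L2} with $a$, $b$, $c$ now yields
\begin{gather}
\|Da\|^2+2\|c\|^2\simeq4n\|b\|^2+\int\langle F,h_0\rangle d\mu,\label{e1}\\
\|Db\|^2\simeq n\|b\|^2+2n\|c\|^2,\qquad\|Dc\|^2\simeq(2n+2)\|c\|^2.\label{e2}
\end{gather}
Let $(da)_{ijl}=\partial_ia_{jl}-\partial_ja_{il}$. The function $\partial_ia_{jl}\partial_ja_{il}-|\dv a|^2$ is the divergence of $a_{jl}\partial_ja_{il}-a_{il}\partial_ja_{jl}$, up to a curvature term $O(K\delta^2e^{-2t})$. Hence $\|\partial a\|^2\simeq\|\dv a\|^2+\frac12\|da\|^2$. Inserting this and \eqref{e0} in \eqref{e1},
$$\|a'\|^2+\|b'\|^2+n(n-4)\|b\|^2+2\|c\|^2+\tfrac12\|da\|^2\simeq\int\langle F,h_0\rangle d\mu.$$
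As $n\geq4$, this controls $c$ and $da$. Then \eqref{e2} controls $Dc$. A contraction of $da$ equals $\dv a+\partial c$, so $\dv a$ is controlled, and so is $b$ by \eqref{e0}. Finally \eqref{e1} and \eqref{e2} control $Da$ and $Db$. Thus
\begin{equation}\label{e3}
\|U\|^2\leq K\Big(\Theta(\Theta+\sqrt\En)+\Big|\int\langle F,h_0\rangle d\mu\Big|\Big).
\end{equation}

For the second derivatives, apply \eqref{ibp} to $Y_p=\langle D_qh,D_pD_qh\rangle-\langle D_ph,D_qD_qh\rangle$. Commuting derivatives gives
$$\tr DY=|D^2h|^2-|\tr D^2h|^2+O(K)|Dh|\big(|D^2h|+|Dh|+\delta e^{-2t}\big),$$
where $\tr D^2h=D_qD_qh$. By \eqref{L1}, $|\tr D^2h|\leq|F|+K(|U|+\delta e^{-2t})$. Hence $\|D^2h\|^2\leq K(\Theta^2+\|U\|^2)$. Together with \eqref{e3} and $\En<\infty$, this proves the lemma.
\end{proof}

The form $h_0$ has no uniform bound in $L^2(\mu)$, so the estimate $|Q|\leq K\delta^2$ is not sufficient. The structure of $Q=Q(h)$ gives more.

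\begin{lemma}\label{null}
Suppose $Lh=Q+f$. Then $\|Q\|\leq K\delta(\delta+\sqrt\En)$. If $q$ is a tangential trace-free form with $|q|\leq1$ and $Dq$ bounded, then
$$\Big|\int\langle Q,q\rangle d\mu\Big|\leq K\big(\delta^2+\En+\delta\sqrt\En\,\|Dq\|\big).$$
\end{lemma}

\begin{proof}
Substitute $\nabla=D+\lambda J$ in $Q$. Replacing $\lambda$ by $1$ and $\lambda'$ by $0$ gives
$$Q=\mathcal Q(h,Dh,D^2h)+O(K\delta^2e^{-2t}).$$
Here $\mathcal Q$ is a smooth $O(m)$-equivariant function, vanishing to second order at $0$, whose derivatives of order at most three are bounded by $K$. If the spheres are replaced by horospheres, with $t=-\log y$, then $\lambda=1$ and the same function $\mathcal Q$ gives $Q$ exactly. The trivial variations are then $D$-parallel, so \eqref{triv} says that $\mathcal Q(h_0,0,0)=0$. By Taylor's formula,
$$Q=\mathcal A(h_0)(U,DU)+O(KZ),\qquad Z=|U|^2+|DU|^2+\delta^2e^{-2t},$$
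where $\mathcal A(h_0)$ is linear and $\mathcal A(0)=0$. This proves the first claim.

The map $-1$ of $\nu^\perp$ fixes $h_0$, and changes the sign of $h_1$ and $\partial h_0$. These two terms therefore do not contribute to the even part of $\mathcal A(h_0)(U,DU)$. The remaining entries of $U$ are $h_2$, $h_0'$ and entries of $DU$. Since $h_2$ and $h_0'$ lie in complementary subspaces, we may write
$$Q^+=\mathcal A_1(h_0)(2mh_2-mh_0')+\mathcal A_2(h_0)DU+O(KZ),\qquad\mathcal A_1(0)=0,\ \mathcal A_2(0)=0.$$
On the other hand, each $J_i$ exchanges even and odd forms, so \eqref{L1} gives
$$Q^++f^+=2mh_2-mh_0'+\mathcal A_3DU+O(K\delta e^{-2t}),$$
with $\mathcal A_3$ parallel. Eliminate $2mh_2-mh_0'$ between these equations, and invert $1-\mathcal A_1(h_0)$, as is possible for $\delta\leq1/K$. The result is
$$Q^+=\mathcal B(h_0)DU+O(K)(Z+\delta|f|),\qquad|\mathcal B(h_0)|\leq K\delta,\quad|D(\mathcal B(h_0))|\leq K|U|.$$
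Pair this with $q$, and integrate the first term by parts using \eqref{ibp}. Since $\int|f|d\mu\leq K\delta S\leq K\delta$, the second claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{outer}]
We treat $Lh=Q+f$; in the linear case, omit $Q$. Since $|f|\leq K\delta$ and $\int|f|d\mu\leq K\delta$, one has $\|f\|\leq K\delta$. Lemma \ref{energy}, and Lemma \ref{null} with $q=h_0/\delta$, give $\En\leq K(\delta^2+\delta\En)$. Hence
\begin{equation}\label{Ebound}
\En\leq K\delta^2.
\end{equation}

Let $\xi$ and $k$ be as in Lemma \ref{green}, and put $Y=\nabla\psi$. Note that $\psi=1$ for $t\leq1$. Green's formula for $\psi h$ reads
\begin{equation}\label{rep}
\langle h(o),\xi\rangle=\int\psi\langle k,Q+f\rangle\,dv+\int\big(\langle\nabla_Yk,h\rangle-\langle k,\nabla_Yh\rangle\big)dv.
\end{equation}
Indeed, cutting off in $\{T\leq t\leq T+1\}$ produces an error at most $K\delta$ times the $\mu$-measure of this set, which tends to $0$ as $T\to\infty$.

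The contribution of $f$ to \eqref{rep} is at most $K\delta S$. That of $Q$ is $\gamma\int\langle Q,\xi_0\rangle d\mu+O(K\delta^2)$, which is $O(K\delta^2)$ by Lemma \ref{null}, \eqref{xi} and \eqref{Ebound}. The last integrand in \eqref{rep} equals
$$\langle D_Yk,h\rangle-\langle k,D_Yh\rangle+2\lambda\langle J_Yk,h\rangle.$$
The form $J_Y\xi_0$ is odd, so it pairs only with $h_1$. By Lemma \ref{green}, the last integral is thus at most
$$K\int\Big(\kappa\chi|h|+|\nabla\log\psi|\big(|U|+\delta e^{-t/2}\big)\Big)d\mu\leq K\sqrt\kappa\,(\sqrt\En+\delta).$$
Here we used Cauchy--Schwarz and parts (i) and (iii) of Lemma \ref{weight}. As $\xi$ is arbitrary, the trace-free part of $h(o)$ is at most $K\delta(\delta+S+\sqrt\kappa)$.

For the trace, \eqref{G1} gives $\Delta(G/\cosh t)\leq(m+1)G/\cosh t$ away from $o$. So the Green function of $-\Delta+2m$ is at most $G/\cosh t\leq2\psi G$. Its integral is $1/2m$, and \eqref{comm} yields $|\tr h(o)|\leq K\delta(\delta+S)$. The bound on $S$ in Lemma \ref{weight} completes the proof.
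\end{proof}

\medskip

{\bf Step III. The Nonlinear Problem.}

\medskip

Assume first that all ends are filled, so that $M$ is compact. Consider the equations
\begin{equation}\label{path}
\Psi(h)=(1-\vartheta)\Psi(0),\qquad0\leq\vartheta\leq1.
\end{equation}

\begin{proposition}\label{apriori}
There are absolute constants $R_*$ and $C_1>1$ such that the following holds, with $K_1=C_1^n$. Let $R_{min}\geq R_*$ and $\varepsilon=(R_*/R_{min})^m$. If $h$ is a smooth solution of \eqref{path} and
$$\delta:=\|h\|_{C^2}+\vartheta\varepsilon\leq1/K_1,$$
then $\delta\leq K_1\vartheta\varepsilon$. Moreover, the linearization $\Psi'(0)$ is injective.
\end{proposition}

\begin{proof}
Let $R_*=\rho^3$, where $\rho\geq4$ will be chosen at the end. Until then, the constants $K$ do not depend on $\rho$.

Multiply $h$ by $\zeta(r/2)$ in each end. This gives a form $\hat h$ of compact support on $N$, with $\|\hat h\|_{C^2}\leq K\delta$. We claim that $|\Psi_{-1}(\hat h)|\leq K\delta w$. Outside the cusps, and where $r\leq2$, the left side vanishes. Where $2\leq r\leq4$, the claim holds because $w\geq4^{-m}$. Where $r\geq4$, \eqref{diff} gives
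$$\Psi_{-1}(h)=\Psi(h)-\Psi(0)+O(K\delta(y/R)^m)=-\vartheta\Psi(0)+O(K\delta w),$$
and $|\vartheta\Psi(0)|\leq K\vartheta\varepsilon w$ by \eqref{err}.

Outside the regions $\{r<\rho\}$ one has $w\leq2\rho^{-s}$. Proposition \ref{outer} therefore gives $|h|\leq K\delta(\delta+\rho^{-9m/10})$ there. On $\{r\leq\rho\}$ one has $\tg=g_{BH}$ and $|Lh|=|Q(h)|\leq K\delta^2$. By Lemma \ref{core},
\begin{equation}\label{sup}
\sup_M|h|\leq K\big(\rho^{4m/5}\delta^2+\rho^{-m/10}\delta\big).
\end{equation}

Next we recover two derivatives. Let $\mathcal D=g^{pq}\nabla_p\nabla_q$, so that $\mathcal Dh=P(h,\nabla h)-P(0,0)+\vartheta\Psi(0)$. Differentiating $j\leq2$ times, and using \eqref{curv}, \eqref{err} and the smallness of $\|h\|_{C^2}$, one finds
$$|\mathcal D\nabla^jh|\leq K\big(\vartheta\varepsilon+|h|+\dots+|\nabla^{j+1}h|\big).$$
Hence the functions $u_j=|\nabla^jh|^2$ satisfy
$$\mathcal Du_j\geq u_{j+1}-K_0\big((\vartheta\varepsilon)^2+u_0+\dots+u_j\big),\qquad j\leq2,$$
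with $1\leq K_0\leq K$. So $u=u_2+2K_0u_1+4K_0^2u_0$ satisfies $\mathcal Du\geq u_1+u_2-K((\vartheta\varepsilon)^2+u_0)$. Evaluating at a maximum of $u$ gives $\delta\leq K(\sup|h|+\vartheta\varepsilon)$. With \eqref{sup},
$$\delta\leq K\big(\rho^{4m/5}\delta^2+\rho^{-m/10}\delta+\vartheta\varepsilon\big).$$
Since $K\leq C^n$, there is an \emph{absolute} $\rho$ with $K\rho^{-m/10}\leq\frac14$ for all $n\geq4$. Fix it, and take $C_1$ so large that $K_1\geq4K\rho^m$ and that the earlier smallness conditions on $\delta$ hold. The first two terms are then absorbed, and $\delta\leq K_1\vartheta\varepsilon$.

If $\Psi'(0)h=0$, scale $h$ so that $\|h\|_{C^2}\leq1/K_1$. The same argument, with $\vartheta=0$ and the linear case of Proposition \ref{outer}, gives $h=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, $M$ compact]
Since $R_{min}\geq3n\ell/16\pi$, we may choose $A$ so that $\ell\geq A/n$ implies $\varepsilon\leq1/(4K_1^2)$. For $v\in C^{2,\alpha}$ with $\|v\|_{C^2}\leq1/(2K_1)$, let $T_\vartheta(v)$ be the solution $h$ of
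$$-(\tg^{-1}-v)^{pq}\nabla_p\nabla_qh+h=v-P(v,\nabla v)+(1-\vartheta)\Psi(0).$$
This equation is uniquely solvable, by the maximum principle for $|h|^2$ and Schauder theory. Bounded sets are mapped to bounded sets of $C^{3,\alpha}$, so $T_\vartheta$ is a compact homotopy. Its fixed points are the solutions of \eqref{path}, and they are smooth.

By Proposition \ref{apriori}, every fixed point has $\|h\|_{C^2}\leq K_1\varepsilon\leq1/(4K_1)$. By the Schauder estimates, $\|h\|_{C^{2,\alpha}}<\Lambda$ for some $\Lambda$, which may depend on $M$. So there are no fixed points on the boundary of
$$\{\|h\|_{C^2}<1/(2K_1),\ \|h\|_{C^{2,\alpha}}<\Lambda\}.$$
At $\vartheta=0$ the only fixed point is $0$, and $1-T_0'(0)=(\nabla^*\nabla+1)^{-1}\Psi'(0)$ is injective. The Leray--Schauder degree is therefore $\pm1$. Hence there is a solution of $\Psi(h)=0$ with $\|h\|_{C^2}\leq K_1\varepsilon$.

The corresponding metric satisfies $\|g-\tg\|_{C^2}+\sup|Ric_g+mg|\leq K\varepsilon$. After increasing $A$, this gives \eqref{close} and $Ric_g\leq-g$. By Lemma \ref{gauge}, $g$ is Einstein.
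\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, $M$ non-compact]
The unfilled ends may have no slopes, so we close them artificially. Attach to each of them a large number $R=H\geq R_{min}$. With $r=H/y$, the metric there is $r^{-2}dr^2+r^2g_{flat}$. Cut the end at $r=1$, and replace $r^2g_{flat}$ by $\bar r^2g_{flat}$. Here $\bar r\geq1$ is a fixed smooth non-decreasing function of $r$, constant near $1$ and equal to $r$ for $r\geq\frac43$. Let $M_H$ be the double of the resulting compact manifold; it satisfies \eqref{curv}.

Fix a cutoff $\eta$, equal to $0$ where $r\leq\frac43$ in these ends, and to $1$ where $r\geq2$ and on the rest of $M_H$. Replace $\Psi$ by
$$\Psi_H(h)=\eta\Psi(h)+(1-\eta)(\nabla^*\nabla h+\Lambda_0h),$$
where
$$\varphi=2\rho/\bar r-1,\qquad\Lambda_0=1+\sup_{r\leq4/3}|\Delta\varphi|/\varphi\leq K.$$
On each doubled region $\{r\leq\rho\}$, the linear part of $\Psi_H$ satisfies the inequality in \eqref{kato} with $\Upsilon=2\eta-(1-\eta)\Lambda_0$. The function $\varphi$ satisfies \eqref{barrier}. For $r\leq\frac43$ this holds by the choice of $\Lambda_0$, and for $r\geq\frac43$ because $(-\Delta-2)r^{-1}=(m-3)r^{-1}\geq0$. So Lemma \ref{core} holds on these regions.

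The operator $\Psi_H$ has the form \eqref{psi}, with leading coefficient $\tg^{-1}-\eta h$. It equals $\Psi$ on the support of $\hat h$. The proof of Proposition \ref{apriori} thus applies, with Proposition \ref{outer} used on each half of $M_H$, and so does the degree argument. We obtain solutions of $\Psi_H(h_H)=0$ with $\|h_H\|_{C^2}\leq K\varepsilon$, uniformly in $H$.

Restrict $h_H$ to one half and let $H\to\infty$. By interior regularity, a subsequence converges smoothly on compact sets to a solution of $\Psi(h)=0$ on $M$, with the same bound. The metric $g$ satisfies \eqref{close}, so it is complete, of finite volume and of bounded curvature, and $X$ is bounded. Lemma \ref{gauge} applies as before.
\end{proof}

\section{Further Results and Remarks.}

{\bf \S 4.1.} We first deduce the two corollaries.

\begin{proof}[Proof of Corollary \ref{count}]
The balls of radius $\frac12$ about the points of the translation lattice of an end are disjoint. So at most $(1+2A/n)^{n-1}\leq e^{2A}$ lattice vectors have length less than $A/n$.
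\end{proof}

\begin{proof}[Proof of Corollary \ref{nonasph}]
Consider the lattice of pairs $(S,v)$, where $S$ is a symmetric integer $2\times2$ matrix and $v\in\Z^{n-2}$. The form $|v|^2-\det S$ has signature $(n,1)$. Let $\Gamma$ be the group of its automorphisms which preserve the future cone and are congruent to $1$ mod $3$. By Minkowski's lemma, an integer matrix of finite order congruent to $1$ mod $3$ is the identity. Hence $N=\Hy^n/\Gamma$ is a manifold of finite volume. Its ends correspond to the orbits of primitive future null vectors $u$. They are toral, by the same lemma applied to the lattice $u^\perp/u$.

The map $\iota(S,v)=(S,-v)$ normalizes $\Gamma$ and fixes a plane $\Hy^2$. The image $\Sigma$ of this plane is a component of the fixed set of $\iota$ on $N$. The congruence group $\Gamma(3)\subset SL(2,\Z)$, acting by $S\mapsto\gamma S\gamma^T$, lies in $\Gamma$. So $\Sigma$ is covered by the four-punctured sphere $\Hy^2/\Gamma(3)$. The punctures correspond to $S=zz^T$ with $z=(1,0),(0,1),(1,\pm1)$. These matrices are distinct mod $3$, so the punctures lie in four different ends of $N$. Comparing Euler characteristics shows that $\Sigma$ is itself a four-punctured sphere.

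Fill these four ends along the loops around the punctures. They are primitive, since every translation parallel to one of them preserves $\Hy^2$. On any other $\iota$-invariant end, take as slope a primitive eigenvector of $\iota$. On ends exchanged by $\iota$, take corresponding slopes. Then $\iota$ extends to an isometric involution of the closed manifold $(M,\tg)$, and $\Sigma$ closes up to a component $S^2$ of its fixed set.

Lift $\iota$ to an involution of the universal cover which fixes a lift of this sphere. If the cover were contractible, the fixed set would be $\Z/2$-acyclic by Smith's theorem \cite[Ch.~III]{Br}, and so could not have $S^2$ as a component. Thus $M$ is not aspherical. It is Einstein by Theorem \ref{main}.
\end{proof}

{\bf \S 4.2.} The order $1/n$ in Theorem \ref{main} is the natural limit of the construction: the core $\{y=R\}$ lies inside the cusp only if $|\sigma|>4\pi/(n-1)$. For a slope of length $1$, this already requires $n\geq14$. It remains open whether every Dehn filling satisfies \eqref{ein} in every dimension $n\geq4$. In the lowest dimensions this would presumably require a non-perturbative argument.

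\appendix
\section{Computations on Hyperbolic Space.}

\begin{proof}[Proof of Lemma \ref{formulas}]
Let $e_i$ be a tangential orthonormal frame. For $h=(a,b,c)$, the definition of $J$ gives
$$J_ih=(b\otimes e_i+e_i\otimes b,\ ce_i-ae_i,\ -2b_i).$$
Therefore
\begin{align*}
\textstyle\sum_iJ_i\partial_ih&=(\partial b+\partial b^T,\ \partial c-\dv a,\ -2\dv b),\\
\textstyle\sum_iJ_iJ_ih&=(2cI-2a,\ -(m+3)b,\ 2\tr a-2mc).
\end{align*}
So $-\sum J_iJ_i$ acts on the three parts of a trace-free form by $2$, $n+2$ and $2n$, and it annihilates $g_{-1}$. This gives $\sum|J_ih|^2\geq2|h|^2$ for trace-free $h$. Since $DJ=0$, $J_\nu=0$ and $\lambda$ is radial,
$$-\nabla^*\nabla=\Delta_D+2\lambda\textstyle\sum_iJ_i\partial_i+\lambda^2\sum_iJ_iJ_i.$$
Now \eqref{L1} and \eqref{L2} follow from $Lh=\nabla^*\nabla h-2h+2(\tr h)g_{-1}$ and $\lambda=1+O(e^{-2t})$. Finally $\sum_i(J_ih)(e_i,\cdot)=nb+(mc-\tr a)\nu$, which gives \eqref{L3}.
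\end{proof}

\begin{proof}[Proof of Lemma \ref{green}]
The function $\sinh^{1-m}t/(m-1)$ is a fundamental solution of $-\Delta-(m-1)$. Since $m-1\geq2$, it bounds the minimal Green function of $-\Delta-2$. The heat kernel of $\nabla^*\nabla$ is bounded in operator norm by the scalar heat kernel \cite{HSU}. Integrating in time, $L=\nabla^*\nabla-2$ on trace-free forms has an equivariant Green kernel, whose value $k$ on $\xi$ satisfies $|k|\leq\sinh^{1-m}t$.

The three parts of a trace-free form are inequivalent, absolutely irreducible $O(m)$-modules. By Schur's lemma,
$$k=\alpha_0(t)\xi_0+\alpha_1(t)\xi_1+\alpha_2(t)\xi_2,\qquad|\alpha|:=\max_j|\alpha_j|\leq\sinh^{1-m}t,$$
with $\alpha_j$ independent of $\xi$. For $t\leq1$, \eqref{G1} gives $|k|\leq KG$. For $t\geq1$, insert $k$ in \eqref{L1}, and take $\xi$ in each summand in turn at the given point. By \eqref{xi}, and since $J_i$ reverses parity,
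\begin{gather}
|\Delta\alpha_0|\leq K(e^{-t}|\alpha_1|+e^{-2t}|\alpha|),\label{a0}\\
|\Delta\alpha_1-n\alpha_1|+|\Delta\alpha_2-2m\alpha_2|\leq Ke^{-t}|\alpha|.\label{a1}
\end{gather}
For $p=m$ and $p=m+\frac12$ one has $(n-\Delta)e^{-pt}\geq e^{-pt}$, and $2m\geq n$. Since $|\alpha|\leq Ke^{(1-m)t}$, the maximum principle on $[1,\infty)$ applied to \eqref{a1} gives $|\alpha_1|+|\alpha_2|\leq Ke^{-mt}$.

Then \eqref{a0} reads $|(\sinh^mt\,\alpha_0')'|\leq Ke^{-t}$. By the mean value theorem, $|\alpha_0'|\leq K$ at some point of $[1,2]$. Hence $\sinh^mt\,\alpha_0'=-m\gamma+O(Ke^{-t})$ with $|\gamma|\leq K$. Integrating from infinity,
$$\alpha_0=\gamma\sinh^{-m}t+O(Ke^{-(m+1)t}).$$
Thus $|\alpha|\leq Ke^{-mt}$, and a second use of \eqref{a1} gives $|\alpha_1|+|\alpha_2|\leq Ke^{-(m+1/2)t}$. Finally $|(\sinh^mt\,\alpha_j')'|\leq K$ for each $j$, so the mean value theorem on $[t,t+1]$ gives $|\alpha_j'|\leq Ke^{-mt}$. With \eqref{xi}, these are the stated bounds.
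\end{proof}

\end{document}
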